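\documentclass{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}

\title{Breaking the $3/2$ Hardness Barrier for Makespan Minimization\\ in the Restricted Assignment Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Makespan minimization on unrelated machines is the min-max counterpart of the Santa Claus problem. In 1987 Lenstra, Shmoys, and Tardos gave a $2$-approximation for it and proved that any ratio below $3/2$ is NP-hard. Their lower bound already holds in the restricted assignment case, where each job has a single size and a set of machines it may run on.

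A long line of work has since improved the upper bounds for this case, and for the same case of the Santa Claus problem. The NP-hardness bound for makespan has stayed at $3/2$, even for unrelated machines.

We raise it to $8/5$. Given a restricted assignment instance with job sizes in $\{1,2,3,5\}$, it is NP-hard to decide whether the optimal makespan is at most $5$ or at least $8$. A variant of the construction settles the approximability of the network version of the problem: for single-source unsplittable flow with uniform capacities, the factor $2$ of Dinitz, Garg, and Goemans is optimal unless $\mathrm P=\mathrm{NP}$.
\end{abstract}

\section{Introduction}

In makespan minimization on unrelated machines there is a set of jobs and a set of machines, and job $j$ takes time $p_{ij}$ on machine $i$. A schedule $\sigma$ maps every job to a machine. We look for a schedule that minimizes the largest load,
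\begin{equation*}
  \max_{i}\ \sum_{j:\,\sigma(j)=i} p_{ij}.
\end{equation*}
Maximizing the smallest load instead gives the Santa Claus problem, where one speaks of players and resources. The two problems are closely related: a $(2-1/\alpha)$-approximation for makespan yields an $(\alpha+\epsilon)$-approximation for Santa Claus~\cite{BLMRS}.

Lenstra, Shmoys, and Tardos~\cite{LST} gave a $2$-approximation for makespan and showed that every ratio below $3/2$ is NP-hard. Improving either bound is one of the ten open problems of Schuurman and Woeginger~\cite{SW}, and the gap is also among the open problems of Williamson and Shmoys~\cite{WS}. A recent account of the state of the art, in which both bounds still stand, is given in~\cite{SST}.

Most of the progress on both problems concerns the \emph{restricted assignment case}. Here each job $j$ has one size $p_j$ and a set of machines on which it is \emph{eligible}, that is, $p_{ij}\in\{p_j,\infty\}$. For Santa Claus, the approach of Bansal and Sviridenko~\cite{BS} led to a constant integrality gap for the configuration LP~\cite{Feige08}, for which the latest bound is $3.4$~\cite{BH}. Bamas, Garg, and Rohwedder~\cite{BGR} carried this approach over to submodular utilities. For makespan, Svensson~\cite{Svensson} proved that the gap of the configuration LP is below $2$. Jansen and Rohwedder~\cite{JR} lowered the bound to $11/6$ and gave an $(11/6+\epsilon)$-approximation in quasi-polynomial time. With two job sizes, ratios below $2$ are known in polynomial time~\cite{CKL,Annamalai}.

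Let us now turn to lower bounds. The known ones rest on a single integrality effect, and it is NP-hard to tell the value $2$ from the value $3$ for makespan~\cite{LST} or from the value $1$ for Santa Claus~\cite{BD}. For makespan, later work obtained the same factor $3/2$ for narrower classes of instances, such as graph balancing~\cite{EKS}. It remained possible that $3/2$ is the true answer, even for unrelated machines. We show that it is not.

\subsection{Overview of results and techniques}

Our main result is the following.

\begin{theorem}\label{thm:main}
Given an instance of makespan minimization in the restricted assignment case with job sizes in $\{1,2,3,5\}$, it is NP-hard to distinguish whether the optimal makespan is at most $5$ or at least $8$.
\end{theorem}

Hence, unless $\mathrm P=\mathrm{NP}$, no polynomial time algorithm achieves a ratio below $8/5$, either in the restricted assignment case or on unrelated machines. This answers the hardness question of Schuurman and Woeginger. The bound also applies to algorithms that only estimate the optimal value. It applies to quasi-polynomial time algorithms as well, unless NP has such algorithms.

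The reduction is given in Section~\ref{sec:reduction}. It combines two ingredients, a hypergraph problem and a fault-tolerant scheduling instance, which we construct in Section~\ref{sec:ingredients}. The only outside results that the proof uses are the PCP theorem and the parallel repetition theorem.

\paragraph{The hypergraph transversal problem.}
Consider a hypergraph in which every hyperedge has exactly $L$ vertices and the vertex set is divided into \emph{parts}. A \emph{transversal} contains exactly one vertex of each part. We call it \emph{sparse} if it contains at most one vertex of every hyperedge. For every constant $L$, it is NP-hard to distinguish hypergraphs that have a sparse transversal from those in which every transversal contains an entire hyperedge.

\paragraph{Our techniques.}
The rounding in~\cite{BS,BGR} depends on a convenient property of the Santa Claus problem. Large resources can be shifted along an alternating path, and only the players at the two ends of the path are affected. This fails for makespan when the large jobs have different sizes. Jansen and Rohwedder~\cite{JR} point to such paths as an obstacle for their local search. We use them to prove hardness.

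Take a path along which jobs of sizes $5$ and $3$ alternate. A schedule of makespan at most $7$ cannot put two consecutive jobs on the same machine, so pushing the first job pushes all of them. Every second machine then exchanges a job of size $3$ for one of size $5$. A single decision thus takes two units of room from as many machines as we like. We build one such \emph{chain} for each vertex of the hypergraph and force the schedule to push the chains of a transversal.

It is not obvious how to profit from this. In a schedule of makespan $5$, a machine on an unpushed chain has room $2$. In a schedule of makespan $7$, a machine on a \emph{pushed} chain still has room $2$. So any gadget that the intended solution can schedule remains schedulable, whichever chains are pushed.

We therefore fill the room with an entire second hard instance. For each hyperedge we add a copy of a $2$-versus-$3$ scheduling instance, built from the same formula as the hypergraph. We split its machines into $L$ groups and put each group on the chain of one vertex of the hyperedge. If the formula is far from satisfiable, then some copy has all its machines on pushed chains, and its load of $3$ comes on top of a job of size $5$. If the formula is satisfiable, then each copy loses at most one group, and we only need the copy to survive this loss. For that we add a few spare machines. By the PCP theorem there are too few of them to rescue an unsatisfiable formula.

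Several of the building blocks are known. The hardness of the transversal problem is a standard kind of consequence of parallel repetition, in the spirit of Feige's analysis for set cover~\cite{Feige98}. A similar statement about cliques underlies the hardness of vector scheduling by Chekuri and Khanna~\cite{CK}. Our $2$-versus-$3$ instance is a variant of the reductions in~\cite{LST,EKS}, with the ring gadget for $3$-dimensional matching from~\cite{GJ}. Jobs of different sizes that carry a truth value between machines appear in the work of Maack and Jansen~\cite{MJ}. What is new, to our knowledge, is the nesting of a fault-tolerant hard instance in the room that the chains control.

\paragraph{Additional implications for unsplittable flows.}
In single-source unsplittable flow~\cite{Kleinberg} we are given a directed graph, a source, and commodities, each with a terminal and a demand. Every commodity is routed from the source to its terminal along one path. With uniform capacities, the goal is to minimize the largest load of an arc. Restricted assignment is the case where every path has two arcs, one from the source to a machine and one from the machine to a job.

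Dinitz, Garg, and Goemans~\cite{DGG} gave a $2$-approximation. Erlebach and Hall~\cite{EH} showed that $2$ cannot be improved if the flow must also respect a cost budget. Without costs, the best lower bound we know of is the $3/2$ inherited from~\cite{LST}. In Section~\ref{sec:flow} we close this gap.

\begin{theorem}\label{thm:flow}
Fix an integer $s\ge 2$. Given an instance of single-source unsplittable flow with demands in $\{1,1/s\}$, it is NP-hard to distinguish whether the optimal maximum load is at most $1$ or at least $2-1/s$. This holds even for acyclic networks in which every path has at most four arcs.
\end{theorem}

\paragraph{A remark on the Santa Claus problem.}
We do not improve the lower bound of $2$ for the Santa Claus problem, and the direct analogue of our chains breaks down there. Suppose that the optimum is $1$ and that we want to rule out values above some $\tau<1/2$. A resource on a chain leaves its owner in need of other resources only if its value is at most $\tau$. An optimal solution then gives this player other resources of value at least $1-\tau>\tau$. These satisfy him on their own, so the chain can stop at him.

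\section{Reduction from the hypergraph transversal problem}\label{sec:reduction}

We start from the following form of the PCP theorem~\cite{ALMSS}, which is due to Feige~\cite{Feige98}.

\begin{proposition}\label{prop:pcp}
There is a constant $\gamma>0$ for which the following problem is NP-hard. The input is a $3$-CNF formula in which every clause has three distinct variables and every variable occurs in exactly five clauses. One has to distinguish \emph{yes-formulas}, which are satisfiable, from \emph{no-formulas}, in which every assignment violates at least a $\gamma$ fraction of the clauses.
\end{proposition}

Throughout, $\varphi$ is such a formula and $M$ is its number of clauses. By taking disjoint copies of $\varphi$ we may assume that $M>20/\gamma$. The next two lemmas provide the ingredients of the reduction. They are proved in Section~\ref{sec:ingredients}.

\begin{lemma}\label{lem:transversal}
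For every fixed integer $L\ge2$, one can construct from $\varphi$ in polynomial time a hypergraph $\HH$, with hyperedges of size $L$ and a partition of its vertices into nonempty parts, such that
\begin{enumerate}
  \item if $\varphi$ is a yes-formula, then $\HH$ has a sparse transversal;
  \item if $\varphi$ is a no-formula, then every transversal of $\HH$ contains a hyperedge.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:tolerant}
Let $L=\lceil 120/\gamma\rceil+1$. One can construct from $\varphi$ in polynomial time a restricted assignment instance $\II$, with job sizes in $\{1,2\}$ and a partition of its machines into groups $G_1,\dots,G_L$, such that
\begin{enumerate}
  \item if $\varphi$ is a yes-formula, then for every $h\in\{1,\dots,L\}$ there is a schedule of $\II$ with makespan at most $2$ that leaves all machines of $G_h$ empty;
  \item if $\varphi$ is a no-formula, then every schedule of $\II$ has makespan at least $3$.
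\end{enumerate}
\end{lemma}

Let $L$ be the constant from Lemma~\ref{lem:tolerant}. We apply both lemmas to the same formula $\varphi$, and combine $\HH$ and $\II$ into an instance $\JJ$ as follows.

\begin{description}
\item[Copies.] For every hyperedge $Q$ of $\HH$ we create a copy $\II_Q$ of $\II$, with its own jobs and machines. The jobs of $\II_Q$ are eligible only on machines of $\II_Q$, exactly as in $\II$. Write $Q=\{w_1,\dots,w_L\}$ in any order. We say that $w_h$ \emph{controls} the machines in the group $G_h$ of $\II_Q$. Every machine of every copy is controlled by exactly one vertex.

\item[Chains.] Let $w$ be a vertex, and let $t_{w,1},\dots,t_{w,D}$ be all the machines that it controls, over all copies. Here $D=D(w)\ge0$. We add \emph{relay machines} $e_{w,1},\dots,e_{w,D+1}$. For $k=1,\dots,D$ we add
\begin{itemize}
  \item a job $A_{w,k}$ of size $5$, eligible on $e_{w,k}$ and $t_{w,k}$;
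  \item a job $B_{w,k}$ of size $3$, eligible on $t_{w,k}$ and $e_{w,k+1}$.
\end{itemize}

\item[Selectors.] For every part $X$ of $\HH$ we add a job $S_X$ of size $3$, which is eligible on the machines $e_{w,1}$ with $w\in X$.
\end{description}

Omitting the index $w$, the chain of a vertex is the following path. Each job is written above the edge that joins its two eligible machines, and its size is written below.
\begin{equation*}
  e_1\ \overset{A_1}{\underset{5}{\longleftrightarrow}}\ t_1\
  \overset{B_1}{\underset{3}{\longleftrightarrow}}\ e_2\
  \overset{A_2}{\underset{5}{\longleftrightarrow}}\ t_2\
  \overset{B_2}{\underset{3}{\longleftrightarrow}}\ \cdots\
  \overset{A_D}{\underset{5}{\longleftrightarrow}}\ t_D\
  \overset{B_D}{\underset{3}{\longleftrightarrow}}\ e_{D+1}
\end{equation*}
The instance $\JJ$ is built in polynomial time and its job sizes lie in $\{1,2,3,5\}$.

\begin{claim}\label{cla:yes}
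If $\varphi$ is a yes-formula, then $\JJ$ has a schedule of makespan at most $5$.
\end{claim}

\begin{proof}
Let $T$ be a sparse transversal of $\HH$. For every part $X$ we put $S_X$ on $e_{w,1}$, where $w$ is the vertex of $T$ in $X$. The chains are scheduled as follows.
\begin{itemize}
  \item If $w\in T$, we put $A_{w,k}$ on $t_{w,k}$ and $B_{w,k}$ on $e_{w,k+1}$, for all $k$.
  \item If $w\notin T$, we put $A_{w,k}$ on $e_{w,k}$ and $B_{w,k}$ on $t_{w,k}$, for all $k$.
\end{itemize}
Each relay machine now has at most one job, and it will receive no other. A machine of a copy has load $5$ if it is controlled by a vertex in $T$, and load $3$ otherwise.

Consider a copy $\II_Q$. Since $|Q\cap T|\le1$, there is a group $G_h$ that contains all its machines of load $5$. By Lemma~\ref{lem:tolerant}, the jobs of $\II_Q$ can be scheduled outside $G_h$ with a total size of at most $2$ on each machine. After doing this for every $Q$, all jobs are scheduled and all loads are at most $5$.
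\end{proof}

\begin{claim}\label{cla:no}
If $\varphi$ is a no-formula, then every schedule of $\JJ$ has makespan at least $8$.
\end{claim}

\begin{proof}
All sizes are integers, so suppose for contradiction that some schedule has makespan at most $7$. Then no machine holds both a job of size $5$ and a job of size $3$. For every part $X$, the job $S_X$ is on $e_{w,1}$ for exactly one $w\in X$. These vertices form a transversal $T$.

Let $w\in T$. We show by induction on $k$ that $A_{w,k}$ is on $t_{w,k}$ for all $k\le D(w)$. Suppose that $e_{w,k}$ holds a job of size $3$, which is true for $k=1$. Then $A_{w,k}$ is not on $e_{w,k}$, so it is on $t_{w,k}$. Therefore $B_{w,k}$ is not on $t_{w,k}$, so it is on $e_{w,k+1}$. Now $e_{w,k+1}$ holds a job of size $3$, which completes the induction. In particular, every machine controlled by a vertex of $T$ holds a job of size $5$.

By Lemma~\ref{lem:transversal}, the transversal $T$ contains a hyperedge $Q$. Thus every machine of $\II_Q$ holds a job of size $5$. The jobs of $\II_Q$ are eligible only on these machines, and by Lemma~\ref{lem:tolerant} they add a load of at least $3$ to one of them. That machine has load at least $8$, a contradiction.
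\end{proof}

Claims~\ref{cla:yes} and~\ref{cla:no}, together with Proposition~\ref{prop:pcp}, prove Theorem~\ref{thm:main}.

\section{Construction of the two ingredients}\label{sec:ingredients}

\subsection{Transversals in hypergraphs}

For an integer $k\ge1$ we define a bipartite graph on $U\cup V$. The set $U$ consists of all $k$-tuples of clauses of $\varphi$, and $V$ of all $k$-tuples of variables. We join $u\in U$ and $v\in V$ if, for every $i$, the $i$-th variable of $v$ occurs in the $i$-th clause of $u$. Every $v\in V$ has $5^k$ neighbors.

A \emph{label} of $u\in U$ specifies, for each of its $k$ clauses, one of the seven satisfying assignments to the variables of that clause. A label of $v\in V$ is a vector in $\{0,1\}^k$. For an edge $uv$ and a label $a$ of $u$, let $\pi_{uv}(a)$ be the vector whose $i$-th entry is the value that the $i$-th assignment in $a$ gives to the $i$-th variable of $v$. Labels $a_u$ and $b_v$ \emph{satisfy} the edge $uv$ if $\pi_{uv}(a_u)=b_v$. We use Raz's parallel repetition theorem~\cite{Raz} in the following form, see also~\cite{Feige98}.

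\begin{proposition}\label{prop:raz}
There is a constant $c>0$, depending only on $\gamma$, such that if $\varphi$ is a no-formula, then every choice of labels satisfies at most a $2^{-ck}$ fraction of the edges.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:transversal}]
Choose a constant $k$ with $2^{-ck}<1/L$. The vertices of $\HH$ are the pairs $(u,a)$, where $u\in U$ and $a$ is a label of $u$. The pairs with the same $u$ form a part, so a transversal is the same as a choice of labels for $U$. We add the hyperedge
\begin{equation*}
  \{(u_1,a_1),\dots,(u_L,a_L)\}
\end{equation*}
whenever $u_1,\dots,u_L$ are distinct neighbors of some $v\in V$ and the vectors $\pi_{u_1v}(a_1),\dots,\pi_{u_Lv}(a_L)$ are pairwise different. There are at most $|V|\cdot(5^k\cdot7^k)^L$ hyperedges. Since $k$ and $L$ are constants, $\HH$ can be built in polynomial time.

Let $\varphi$ be a yes-formula. A satisfying assignment induces labels $a_u$ and $b_v$ that satisfy every edge. Consider the transversal $\{(u,a_u):u\in U\}$ and a hyperedge that was added for $v$. If its vertex $(u_i,a_i)$ belongs to the transversal, then $\pi_{u_iv}(a_i)=b_v$. The $L$ vectors are pairwise different, so this happens for at most one $i$. Hence the transversal is sparse.

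Now let $\varphi$ be a no-formula, and suppose that a transversal $\{(u,a_u):u\in U\}$ contains no hyperedge. Then for every $v\in V$ the vectors $\pi_{uv}(a_u)$, over the neighbors $u$ of $v$, take at most $L-1$ different values. Let $b_v$ be the most frequent one. These labels satisfy at least a $1/(L-1)$ fraction of the edges at every $v$, and therefore of all edges. This contradicts Proposition~\ref{prop:raz}.
\end{proof}

\subsection{Instances that tolerate the loss of a group}

We first construct a \emph{base instance}, in which a no-formula forces many jobs to stay unscheduled. Then we add the spare machines. For each variable $x$, we number its five occurrences by $k\in\mathbb Z_5$.

\begin{description}
\item[Machines.] For every variable $x$, every $k\in\mathbb Z_5$, and every $\beta\in\{0,1\}$ there is a machine $(x,k,\beta)$. We call $\beta$ its \emph{side}. The formula has $3M$ occurrences of variables, so there are $6M$ machines.

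\item[Variable jobs.] For every $x$ and $k$ there is a job $P_{x,k}$ of size $2$, eligible on $(x,k,0)$ and $(x,k,1)$. There is also a job $N_{x,k}$ of size $1$, eligible on $(x,k,1)$ and $(x,k+1,0)$.

\item[Clause jobs.] For every clause $C$ there is a job of size $1$. It is eligible on $(x,k,\beta)$ if the $k$-th occurrence of $x$ is in $C$ and setting $x=\beta$ satisfies $C$.
\end{description}

\begin{claim}\label{cla:base}
If $\varphi$ is a yes-formula, then the base instance has a schedule of makespan at most $2$. If $\varphi$ is a no-formula, then every partial schedule of makespan at most $2$ leaves at least $\gamma M/5$ jobs unscheduled.
\end{claim}

\begin{proof}
Take a satisfying assignment. If it sets $x=\beta$, we put the five jobs $P_{x,k}$ on side $1-\beta$ and the five jobs $N_{x,k}$ on side $\beta$. Each machine of $x$ on side $\beta$ then holds exactly one job, of size $1$. We put every clause job on the machine of one of its satisfied literals. This machine has load $1$ so far, and no other clause job is eligible on it. Hence the makespan is at most $2$.

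For the second statement, consider a partial schedule of makespan at most $2$. A machine that holds a job $P_{x,k}$ holds nothing else. Call a variable \emph{intact} if all ten of its jobs are scheduled.

Let $x$ be intact, and suppose that $P_{x,k}$ is on side $1$. Then $N_{x,k}$ is on $(x,k+1,0)$, and so $P_{x,k+1}$ is on side $1$ as well. The indices are cyclic, so all five jobs $P_{x,k}$ are on the same side. We give $x$ the value of the other side. Variables that are not intact get arbitrary values.

Suppose that the job of a clause $C$ is scheduled and that the three variables of $C$ are intact. The job is on some machine $(x,k,\beta)$, which does not hold $P_{x,k}$. So $x$ has the value $\beta$, and $C$ is satisfied. It follows that for every violated clause, either its own job or a job of one of its variables is unscheduled. One unscheduled job accounts in this way for at most five clauses. If $\varphi$ is a no-formula, then at least $\gamma M$ clauses are violated, and the bound follows.
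\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tolerant}]
Let $g=\lceil 6M/(L-1)\rceil$. We divide the $6M$ machines of the base instance arbitrarily into groups $G_1,\dots,G_{L-1}$ of at most $g$ machines each. The group $G_L$ consists of $g$ new \emph{spare machines}, on which every job is eligible. This is the instance $\II$.

Let $\varphi$ be a yes-formula, and take the schedule from Claim~\ref{cla:base}. It leaves $G_L$ empty. To empty a group $G_h$ with $h<L$, we move the jobs of each of its machines to a spare machine of their own. There are enough spare machines for this, and the makespan stays at most $2$.

Let $\varphi$ be a no-formula, and suppose that $\II$ has a schedule of makespan at most $2$. Every job has size at least $1$, so the number of jobs on spare machines is at most
\begin{equation*}
  2g\ \le\ \frac{12M}{L-1}+2\ \le\ \frac{\gamma M}{10}+2\ <\ \frac{\gamma M}{5}.
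\end{equation*}
Here we used that $L-1\ge120/\gamma$ and $M>20/\gamma$. The other jobs form a partial schedule of the base instance with makespan at most $2$, which contradicts Claim~\ref{cla:base}. The sizes are integers, so every schedule of $\II$ has makespan at least $3$.
\end{proof}

\section{Further connections between transversals and unsplittable flows}\label{sec:flow}

In Section~\ref{sec:reduction} the same machine both passes on the push of a chain and provides the room that the push takes away. This is what limits the ratio. In a network the two tasks can be given to two consecutive arcs of a path. A chain then takes away the whole capacity of an arc, and no second hard instance is needed.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We apply Lemma~\ref{lem:transversal} with $L=s$ and build the following network with source $r$. Every commodity has a terminal of its own, and terminals have no outgoing arcs. We call a commodity \emph{large} if its demand is $1$ and \emph{small} if its demand is $1/s$.

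\begin{description}
\item[Chains.] Let $w$ be a vertex of $\HH$, and let $Q_1,\dots,Q_D$ be the hyperedges that contain it. We add nodes $m_{w,0},\dots,m_{w,D}$, each with an arc from $r$. For $k=1,\dots,D$ we add a node $q_{w,k}$ and the arc $(m_{w,k},q_{w,k})$, which we call a \emph{test arc} of $Q_k$. We also add a large commodity $(w,k)$, whose terminal has incoming arcs from $m_{w,k-1}$ and from $q_{w,k}$.

\item[Selectors.] For every part $X$ we add a large commodity, whose terminal has incoming arcs from the nodes $m_{w,0}$ with $w\in X$.

\item[Filters.] For every test arc $(m_{w,k},q_{w,k})$ we add $s$ \emph{filter nodes}. Each filter node $f$ has arcs $(r,f)$ and $(f,m_{w,k})$. It comes with $s-1$ small commodities, whose terminals have a single incoming arc, from $f$.

\item[Pools.] Every hyperedge $Q$ has $s$ test arcs, one for each of its vertices. We add $s(s-1)$ small commodities for $Q$, whose terminals have incoming arcs from the heads of these $s$ test arcs.
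\end{description}

The network is acyclic and has polynomial size. Its longest paths lead from $r$ through nodes $f$, $m_{w,k}$, and $q_{w,k}$ to a terminal, and so have four arcs. In every routing, the commodities of a filter node $f$ put a load of $1-1/s$ on the arc $(r,f)$.

Let $\varphi$ be a yes-formula, and let $T$ be a sparse transversal. The selector of a part $X$ uses the arc $(r,m_{w,0})$, where $w$ is the vertex of $T$ in $X$. If $w\in T$, the commodity $(w,k)$ uses the arc $(r,m_{w,k})$ and then the test arc. If $w\notin T$, it uses the arc $(r,m_{w,k-1})$ and goes directly to its terminal. The paths of the large commodities are arc-disjoint.

For every hyperedge $Q$, at least $s-1$ of its test arcs are still unused. Through each of $s-1$ unused test arcs we send $s$ commodities of the pool of $Q$, one via each filter node of that arc. These test arcs get load $1$, and every arc $(r,f)$ has load at most $(1-1/s)+1/s=1$. Thus all loads are at most $1$.

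Now let $\varphi$ be a no-formula, and suppose that some routing has all loads strictly below $2-1/s$. Then no large commodity uses an arc $(r,f)$. A large commodity can therefore enter a node $m_{w,k}$ only through the arc $(r,m_{w,k})$, and at most one large commodity does so.

The selector of each part $X$ passes through $m_{w,0}$ for exactly one $w\in X$. These vertices form a transversal $T$. Let $w\in T$. The commodity $(w,1)$ cannot pass through $m_{w,0}$, so it passes through $m_{w,1}$ and uses the test arc there. Then $(w,2)$ cannot pass through $m_{w,1}$, and so on. By induction, every test arc on the chain of $w$ carries a large commodity.

By Lemma~\ref{lem:transversal}, the transversal $T$ contains a hyperedge $Q$. Each of the $s$ test arcs of $Q$ carries a large commodity. Every commodity of the pool of $Q$ also uses one of these arcs, because the head of a test arc has no other incoming arc. The total load of the $s$ arcs is therefore at least $s+(s-1)$. One of them has load at least $2-1/s$, a contradiction.
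\end{proof}

Dinitz, Garg, and Goemans~\cite{DGG} turn any fractional flow that meets the demands into an unsplittable one in polynomial time, increasing the load of each arc by at most the largest demand. The fractional optimum and the largest demand are both lower bounds on the optimal maximum load, so this is a $2$-approximation. Since $s$ is arbitrary, Theorem~\ref{thm:flow} shows that no constant below $2$ is possible unless $\mathrm P=\mathrm{NP}$. In contrast, restricted assignment with two job sizes has a polynomial time $(17/9+\epsilon)$-approximation~\cite{Annamalai}. That guarantee therefore cannot be extended from paths with two arcs to paths with four.

\section{Conclusion}

We showed that makespan minimization is NP-hard to approximate within any factor below $8/5$, already in the restricted assignment case. For single-source unsplittable flow with uniform capacities we showed that the factor $2$ is optimal. For scheduling, our result does not determine the exact threshold. In the restricted assignment case, the best ratio that can be achieved for estimating the optimum now lies between $8/5$ and $11/6$, assuming $\mathrm P\ne\mathrm{NP}$.

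The reduction of Section~\ref{sec:reduction} can be read as an amplification step. With chain jobs of sizes $a+b$ and $b$, it turns a fault-tolerant gap of $a$ versus $b$ into a gap of $a+b$ versus $a+2b$. Repeating this step would give the ratios $3/2$, $8/5$, $21/13,\dots$, which tend to the golden ratio. We are not able to repeat it. A single job moved to a spare machine cuts an entire chain, so our instances lack the robustness of Claim~\ref{cla:base}. It would be interesting to know whether the gap of $5$ versus $8$ can be made robust in this sense.

Two other questions remain open. One is whether the bound of $3/2$ can be improved for graph balancing, where every job has two eligible machines. The other is whether the restricted Santa Claus problem, with linear or submodular utilities, is NP-hard to approximate within some factor larger than $2$.

\begin{thebibliography}{99}

\bibitem{Annamalai}
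C.~Annamalai. Lazy local search meets machine scheduling. arXiv:1611.07371, 2016.

\bibitem{ALMSS}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{Journal of the ACM}, 45(3), 1998.

\bibitem{BGR}
E.~Bamas, P.~Garg, and L.~Rohwedder. The submodular Santa Claus problem in the restricted assignment case. In \emph{ICALP}, 2021. arXiv:2011.06939.

\bibitem{BLMRS}
E.~Bamas, A.~Lindermayr, N.~Megow, L.~Rohwedder, and J.~Schl\"oter. Santa Claus meets makespan and matroids: Algorithms and reductions. In \emph{SODA}, 2024.

\bibitem{BS}
N.~Bansal and M.~Sviridenko. The Santa Claus problem. In \emph{STOC}, 2006.

\bibitem{BD}
I.~Bez\'akov\'a and V.~Dani. Allocating indivisible goods. \emph{ACM SIGecom Exchanges}, 5(3), 2005.

\bibitem{BH}
K.~Boehmer and C.-C.~Huang. Integrality gap of 3.4 for Santa Claus: A topology-based analysis. arXiv:2611.15392, 2026.

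\bibitem{CKL}
D.~Chakrabarty, S.~Khanna, and S.~Li. On $(1,\epsilon)$-restricted assignment makespan minimization. In \emph{SODA}, 2015.

\bibitem{CK}
C.~Chekuri and S.~Khanna. On multidimensional packing problems. \emph{SIAM Journal on Computing}, 33(4), 2004.

\bibitem{DGG}
Y.~Dinitz, N.~Garg, and M.~X.~Goemans. On the single-source unsplittable flow problem. \emph{Combinatorica}, 19(1), 1999.

\bibitem{EKS}
T.~Ebenlendr, M.~Kr\v{c}\'al, and J.~Sgall. Graph balancing: A special case of scheduling unrelated parallel machines. \emph{Algorithmica}, 68(1), 2014.

\bibitem{EH}
T.~Erlebach and A.~Hall. NP-hardness of broadcast scheduling and inapproximability of single-source unsplittable min-cost flow. \emph{Journal of Scheduling}, 7(3), 2004.

\bibitem{Feige98}
U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{Journal of the ACM}, 45(4), 1998.

\bibitem{Feige08}
U.~Feige. On allocations that maximize fairness. In \emph{SODA}, 2008.

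\bibitem{GJ}
M.~R.~Garey and D.~S.~Johnson. \emph{Computers and Intractability}. Freeman, 1979.

\bibitem{JR}
K.~Jansen and L.~Rohwedder. A quasi-polynomial approximation for the restricted assignment problem. \emph{SIAM Journal on Computing}, 49(6), 2020. arXiv:1701.07208.

\bibitem{Kleinberg}
J.~M.~Kleinberg. Single-source unsplittable flow. In \emph{FOCS}, 1996.

\bibitem{LST}
J.~K.~Lenstra, D.~B.~Shmoys, and \'E.~Tardos. Approximation algorithms for scheduling unrelated parallel machines. \emph{Mathematical Programming}, 46, 1990. Preliminary version in \emph{FOCS}, 1987.

\bibitem{MJ}
M.~Maack and K.~Jansen. Inapproximability results for scheduling with interval and resource restrictions. arXiv:1907.03526, 2019.

\bibitem{Raz}
R.~Raz. A parallel repetition theorem. \emph{SIAM Journal on Computing}, 27(3), 1998.

\bibitem{SST}
B.~Schieber, H.~Shachnai, and T.~Tamir. Trusted advice for scheduling on unrelated machines. arXiv:2611.29883, 2026.

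\bibitem{SW}
P.~Schuurman and G.~J.~Woeginger. Polynomial time approximation algorithms for machine scheduling: Ten open problems. \emph{Journal of Scheduling}, 2(5), 1999.

\bibitem{Svensson}
O.~Svensson. Santa Claus schedules jobs on unrelated machines. \emph{SIAM Journal on Computing}, 41(5), 2012.

\bibitem{WS}
D.~P.~Williamson and D.~B.~Shmoys. \emph{The Design of Approximation Algorithms}. Cambridge University Press, 2011.

\end{thebibliography}

\end{document}
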